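\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{uha}{Uniform Hypoellipticity Assumption}
\newtheorem*{nca}{Non-characteristic Boundary Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cf}{\mathcal F}
\newcommand{\cy}{\mathcal Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\bw}{\mathbf w}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Precise Boundary Estimates for Hypoelliptic Differential Equations driven by Fractional Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a hypoelliptic differential equation driven by a fractional Brownian motion with Hurst parameter $H>1/4$, stopped when it leaves a smooth domain with non-characteristic boundary. We prove matching small time upper and lower bounds for the density of the killed solution, and for the joint density of the exit time and place. The killed density vanishes like the distance to the boundary raised to the power $(1-H)/H$, in both space variables. In a bounded domain we obtain a two-sided estimate for the Poisson kernel. For fractional Brownian motion on a half-line, this establishes the boundary exponent predicted by Zoia, Rosso and Majumdar.
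\end{abstract}

\tableofcontents

\section{Introduction.}

Section \ref{s:back} presents the problem and the earlier work. The results are stated in Section \ref{s:main}, and Section \ref{s:strat} outlines their proofs.

\subsection{Background and motivation.}\label{s:back}

Let $B$ be an $m$-dimensional fractional Brownian motion with Hurst parameter $H\in(1/4,1)$. Consider the rough differential equation
\begin{equation}\label{sde}
dX_t=\sum_{i=1}^m V_i(X_t)\,dB^i_t,\qquad X_0=x\in\R^N .
\end{equation}
Under H\"ormander's condition $X_t$ has a smooth density \cite{CF,CHLT}. Geng, Ouyang and Tindel \cite{GOT} asked whether the program of Kusuoka and Stroock \cite{KS} can be carried out for \eqref{sde}. They proved that the control distance of \eqref{sde} is locally equivalent to the sub-Riemannian distance. They also proved that near the diagonal the density is bounded below by the inverse volume of a ball of radius $t^H$. Hitting probabilities of compact sets are studied in \cite{BNOT,GW}, and tails in \cite{BG,BGW}.

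These results concern the solution in the whole space. For diffusions, much of the use of heat kernels lies in boundary problems: where and when does the process leave a domain, and how is it distributed if it has not left yet? Ben Arous, Kusuoka and Stroock \cite{BKS} treated the Poisson kernel of hypoelliptic diffusions. The sharp bounds for the Dirichlet heat kernel of the Laplacian are due to Davies \cite{Da} and Zhang \cite{Zh}, and Gaussian bounds for subelliptic boundary problems are given in \cite{St}. This theory rests on a generator and on the Markov property. Neither is available when $H\ne1/2$.

Little is known even for $X=x+B$ on a half-line. Molchan \cite{Mo} proved that $\P(\sup_{[0,T]}B\le1)=T^{H-1+o(1)}$. This was refined in \cite{Au,AGP}, where the lower bounds lose a power of a logarithm. By a scaling argument, Zoia, Rosso and Majumdar \cite{ZRM} predicted that the density of the killed process vanishes at the boundary with exponent
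\[
\theta:=\frac{1-H}{H}.
\]
The prediction has been checked numerically and by a formal expansion around $H=1/2$ \cite{WMR}. The same exponent is predicted for the gambler's ruin problem \cite{MRZ}. We know of no proof of the prediction of \cite{ZRM}, and of no sharp estimate on the killed density or on the exit distribution of \eqref{sde} for any $H\neq1/2$. This paper provides such estimates, in the hypoelliptic setting of \cite{GOT}.

\subsection{Statement of main results.}\label{s:main}

For a word $\alpha$, let $V_{[\alpha]}$ be the corresponding iterated Lie bracket.

\begin{uha}
The fields $V_i$ are $C_b^\infty$, and there are $l_0\ge1$ and $c>0$ such that $\sum_{|\alpha|\le l_0}\langle V_{[\alpha]}(x),\zeta\rangle^2\ge c|\zeta|^2$ for all $x,\zeta\in\R^N$.
\end{uha}

\begin{nca}
The domain is $D=\{\rho>0\}$ with $\rho\in C_b^\infty(\R^N)$. For some $\kappa\in(0,1]$, the vector $V\rho:=(V_1\rho,\dots,V_m\rho)$ satisfies $|V\rho|\ge\kappa$ on $\{|\rho|\le\kappa\}$.
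\end{nca}

Both assumptions are in force throughout. The second one makes $\rho$ comparable on $D$ to $1\wedge\operatorname{dist}(\cdot,\partial D)$. For uniformly elliptic fields, every bounded smooth domain can be described in this way.

Let $d$ be the sub-Riemannian distance of $V_1,\dots,V_m$, and let $v(x,r)$ be the Lebesgue measure of the ball $B_d(x,r)$. Let $\tau$ be the exit time of $X$ from $D$, and define $p_D$ by
\[
\P(\tau>t,\ X_t\in dy)=p_D(t,x,y)\,dy .
\]
Our bounds involve the functions
\[
\Psi_t(x):=\Big(1\wedge\frac{\rho(x)}{t^H}\Big)^{\theta},\qquad
\Gamma_c(t,x,y):=\frac1{v(x,t^H)}\exp\Big(-c\,\frac{(d(x,y)\wedge1)^2}{t^{2H}}\Big).
\]
We truncate $d$ because the tails need not be Gaussian at large distances when $H<1/2$ \cite{BG}.

\begin{thm}\label{t1}
There are constants $C,t_0,r_0>0$ such that the following holds for every $x\in D$.

\noindent(i) For $t\le1$ and almost every $y\in D$,
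\[
p_D(t,x,y)\le C\,\Psi_t(x)\,\Psi_t(y)\,\Gamma_{1/C}(t,x,y).
\]
(ii) For $t\le t_0$ and almost every $y\in D$ with $d(x,y)<r_0$,
\[
p_D(t,x,y)\ge C^{-1}\,\Psi_t(x)\,\Psi_t(y)\,\Gamma_{C}(t,x,y).
\]
If $D$ is bounded and connected, the condition $d(x,y)<r_0$ can be dropped.
\end{thm}

For $H=1/2$ we have $\theta=1$, and this is the classical form of the Dirichlet heat kernel bounds. The next result describes the exit. We write $dS$ for surface measure on $\partial D$.

\begin{thm}\label{t2}
For every $x\in D$, the law of $(\tau,X_\tau)$ on $\{\tau<\infty\}$ has a density $q(t,x,z)$ with respect to $dt\,dS(z)$. Almost everywhere,
\[
C^{-1}\,t^{H-1}\,\Psi_t(x)\,\Gamma_C(t,x,z)\le q(t,x,z)\le C\,t^{H-1}\,\Psi_t(x)\,\Gamma_{1/C}(t,x,z).
\]
The upper bound holds for $t\le1$. The lower bound holds for $t\le t_0$ and $d(x,z)<r_0$, and the last condition can be dropped if $D$ is bounded and connected.
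\end{thm}

In a bounded domain the exit position admits an estimate with no restriction at all.

\begin{thm}\label{t3}
Let $D$ be bounded and connected. Then $\tau<\infty$ almost surely, and $X_\tau$ has a density $P_D(x,\cdot)$ with respect to $dS$. For every $x\in D$ and almost every $z\in\partial D$,
\[
P_D(x,z)\asymp\Big(\frac{\rho(x)}{d(x,z)}\Big)^{\theta}\,\frac{d(x,z)}{v(x,d(x,z))}.
\]
In the elliptic case this reads $P_D(x,z)\asymp\operatorname{dist}(x,\partial D)^\theta\,|x-z|^{1-N-\theta}$.
\end{thm}

For an interval, Theorem \ref{t3} gives the gambler's ruin exponent of \cite{MRZ}. On a half-line no rough path theory is needed, and every Hurst parameter is allowed.

\begin{cor}\label{c4}
Let $H\in(0,1)$, $N=m=1$, $X=x+B$ and $D=(0,\infty)$. For all $t,x>0$ and almost every $y>0$, the density $p_D(t,x,y)$ is bounded above and below by expressions of the form
\[
C\Big(1\wedge\frac x{t^H}\Big)^{\theta}\Big(1\wedge\frac y{t^H}\Big)^{\theta}\,\frac1{t^H}\exp\Big(-c\,\frac{(x-y)^2}{t^{2H}}\Big).
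\]
Moreover, $\P(\sup_{[0,T]}B\le1)\asymp T^{H-1}$ for $T\ge1$.
\end{cor}

\subsection{Strategy and outlook.}\label{s:strat}

To first order, a path from $x$ to $y$ stays in $D$ when two scalar fractional Brownian motions stay above barriers. One runs forward from time $0$ and the other backward from time $t$. The probability of this event tends to zero as $x$ or $y$ approaches the boundary, so H\"older's inequality would destroy the exponent. We therefore need estimates on the noise \emph{conditionally} on survival.

\noindent\emph{(i)} Log-concavity and Slepian's inequality show that moving a barrier changes the survival probability by a bounded factor, provided the displacement is summable over dyadic scales. The influence of distant increments is a displacement of this kind. This gives the survival probability up to constants, and it shows that the conditioned noise still has Gaussian tails in rough path norm.

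\noindent\emph{(ii)} Densities are estimated by varying the noise in $N$ directions which do not affect it near the two endpoints. This is done in the rescaled coordinates of Nagel, Stein and Wainger \cite{NSW}.

Several ideas come from earlier work. Obtaining the persistence exponent from the growth of the expected supremum is the idea of \cite{Mo,AGP}. Cameron--Martin shifts of barriers appear in \cite{AD}. Finite dimensional slicing is the method of \cite{DLS}, the reduction of non-degeneracy to the signature follows \cite{KS,GOT}, and Lemma \ref{l:stay} uses Borell's inequality in the manner of \cite{CLL}.

We do not prove that $p_D/\rho^\theta$ has a boundary limit, and we do not treat characteristic boundary points.

\medskip
\noindent\textbf{Organization of the present paper.} Section \ref{s2} collects Gaussian and rough path tools. Section \ref{s3} deals with fractional Brownian motion itself. Sections \ref{s4} and \ref{s5} contain the upper and lower estimates for the equation, and Section \ref{s6} completes the proofs.

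\medskip
\noindent\textbf{Notation.} Positive constants $c,C$ depend only on $H,V,\rho$ and may change from line to line. We write $f\asymp g$ when $cg\le f\le Cg$, and $w_{s,u}=w_u-w_s$. We fix
\[
0<\eta<\min\Big\{H-\frac14,\ \frac{1-H}2,\ \frac H{2l_0+3}\Big\},\qquad \gamma:=H-\eta,\qquad\beta:=H+\eta .
\]
Thus $\beta<1$, and
\begin{equation}\label{exps}
2H-4\eta>\beta,\qquad (H-2\eta)l_0>H(l_0-1)+\eta .
\end{equation}
Our barriers are multiples of the functions
\[
e_h(s):=s^{\beta}+h^\eta(s+h)^{H-\eta},\qquad h\in(0,1].
\]
Note that $e_h(s)\ge s^\beta+h^H$.

\section{Preliminary results.}\label{s2}

\subsection{Gaussian tools.}

We refer to \cite{Bo} for the classical facts on Gaussian measures. The process $B$ is defined on the whole line, and $\cf_J$ is the $\sigma$-field of its increments in an interval $J$. The Cameron--Martin norm is given by
\begin{equation}\label{cmnorm}
\|g\|^2=c_H\int_\R|\widehat{\dot g}(\omega)|^2|\omega|^{2H-1}d\omega .
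\end{equation}
The Wiener integral $I(g)$ satisfies $\E[I(g)B_{s,u}]=g_{s,u}$. Hence $I(g)$ is independent of the increments of $B$ in any union of intervals on which $\dot g=0$. For every event $A$,
\begin{equation}\label{cm}
\P(A)=\E\big[\mathbf 1_A(B+g)\,e^{-I(g)-\|g\|^2/2}\big].
\end{equation}
Applying this to $A\pm g$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{cs}
\P(A)^2\le e^{\|g\|^2}\,\P(A+g)\,\P(A-g).
\end{equation}
We also use Fernique's theorem: if a seminorm of a centered Gaussian process has mean at most $K$, then its exponential moments are bounded in terms of $K$.

\begin{lem}\label{l:cond}
Let $|\cdot|$ be a weighted supremum seminorm on paths. Let $A(\lambda)$, $\lambda\ge1$, be increasing sets of paths such that $A(\lambda)+w\subset A(\lambda+|w|)$ and $\P(A(\lambda))\le Me^{a\lambda}$. Put $g=\E[B\,|\,\cf_J]$ and assume that $\E|g|\le K$. Then
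\[
\P(A(\lambda)\,|\,\cf_J)\le 2Me^{a(\lambda+|g|+2K)},
\]
also when $\lambda$ is $\cf_J$-measurable. In particular, for constant $\lambda$ and $\cf_J$-measurable $Z\ge0$, we have $\E[Z\mathbf 1_{A(\lambda)}]\le C_{a,K}Me^{a\lambda}\|Z\|_{L^2}$.
\end{lem}

\begin{proof}
The process $\hat B=B-g$ is independent of $\cf_J$, and $B\in A(\lambda)$ implies $\hat B\in A(\lambda+|g|)$. Let $g'$ be an independent copy of $g$. Then $\hat B+g'$ has the law of $B$ and $\P(|g'|\le2K)\ge1/2$. Hence $\P(\hat B\in A(\mu))\le2\P(B\in A(\mu+2K))$ for every $\mu\ge 1$. This gives the first claim. The second follows from the Cauchy--Schwarz inequality and Fernique's theorem.
\end{proof}

\begin{lem}\label{l:pred}
Let $J$ have length $\ell$ and put $g=\E[B\,|\,\cf_J]$.

\noindent(i) The path $g$ is locally absolutely continuous away from $J$. At distance $a$ from $J$, we have $\|\dot g_s\|_{L^2}\le C\ell^{1-H}a^{2H-2}(1+\ell/a)$.

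\noindent(ii) If $J=[-h,0]$ with $h\le1$, then $\E\sup_{0\le s\le1}|g_{0,s}|/e_h(s)\le C$.
\end{lem}

\begin{proof}
We may work with one coordinate. Let $s<u$ lie on the same side of $J$. Then $\|g_{s,u}\|_{L^2}$ is the Cameron--Martin norm over $J$ of the path $\psi$ with
\[
\dot\psi_r=H(2H-1)\int_s^u|r-r'|^{2H-2}dr' .
\]
Extend $\dot\psi$ to a compactly supported Lipschitz function. By \eqref{cmnorm} and scaling, the norm is at most $C\ell^{1-H}(\sup_J|\dot\psi|+\ell\sup_J|\ddot\psi|)$. This proves (i).

For (ii), Jensen's inequality gives $\E\sup_{s\le h}|g_{0,s}|\le Ch^H$. For $s\ge h$ we have
\[
|g_{h,s}|\le h^\eta s^{H-\eta}\int_h^\infty h^{-\eta}u^{\eta-H}|\dot g_u|\,du .
\]
By (i), the integral has mean at most $Ch^{1-\beta}\int_h^\infty u^{\beta-2}du\le C$.
\end{proof}

\subsection{Rough differential equations and rescaled coordinates.}\label{s:rde}

The facts on rough paths below can be found in \cite[Chapters 9--11 and 15]{FV}. For a geometric rough path $\bw$ on an interval $J$, let $|\bw|_J$ be its homogeneous $1/\gamma$-variation norm and $\|\bw\|_J$ its homogeneous $\gamma$-H\"older norm. Thus $|\bw|_J\le\|\bw\|_J|J|^\gamma$. The lift $\bB$ of $B$ is such that
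\[
\Lambda:=\|\bB\|_{[0,1]}
\]
has Gaussian tails, and $\|\bB\|_J$ has the law of $|J|^\eta\Lambda$.

We write $\bw+g$ for the translate of $\bw$ by a path $g$. Off a null set, the lift of $B+g$ is $\bB+g$ for all Cameron--Martin paths $g$. Translation is continuous, and $|\bw+g|_J\le C(|\bw|_J+\operatorname{length}_J(g))$. The same holds for H\"older norms, with $\sup|\dot g|$ in place of the length when $|J|\le1$.

Let $dX=V(X)\,d\bw$ on $J=[a,b]$. Then
\begin{equation}\label{taylor}
|\rho(X_b)-\rho(X_a)|\le C|\bw|_J,\qquad
|\rho(X_b)-\rho(X_a)-V\rho(X_a)\cdot w_{a,b}|\le C|\bw|_J^2 ,
\end{equation}
and the same is true with $a$ and $b$ interchanged. For $|\bw|_J\le1$ these are Euler estimates, and otherwise they follow from the boundedness of $\rho$.

Suppose now that $|\bw|_J$ is bounded and that $\chi=(\chi_1,\dots,\chi_N)$ are smooth paths of bounded length. Then the Jacobian $\mathcal J_s$ of the flow from time $a$ and its inverse are bounded. The solution driven by $\bw+\xi\cdot\chi$ has bounded first and second derivatives in $\xi$ on bounded sets, and at $\xi=0$,
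\begin{equation}\label{deriv}
\partial_{\xi_k}X_b=\mathcal J_b\sum_i\int_a^b\mathcal J_s^{-1}V_i(X_s)\,d\chi^i_k(s).
\end{equation}

We use the scaling maps of \cite{NSW}, in the form given in \cite[Section 7]{SS}. Let $\mathbb B$ be the Euclidean unit ball.

\begin{prop}\label{p:nsw}
For $z\in\R^N$ and $r\le1$ there is a diffeomorphism $\Phi_{z,r}$ from $\mathbb B$ onto an open subset of $B_d(z,Cr)$, with $\Phi_{z,r}(0)=z$ and $|\det D\Phi_{z,r}|\asymp v(z,r)$. The pullbacks $\hat V_i$ of the fields $rV_i$ satisfy the uniform hypoellipticity assumption on $\mathbb B$, with all bounds independent of $z$ and $r$. Moreover, $v(z,1)\asymp1$ and
\begin{equation}\label{vol}
c(r'/r)^N\le v(z,r')/v(z,r)\le C(r'/r)^{Nl_0},\qquad r\le r'\le1.
\end{equation}
\end{prop}

In these coordinates, the equation $dX=V(X)\,d\bw$ is driven by the dilated path $r^{-1}\bw$. A solution which meets $\frac14\mathbb B$ stays in $\frac12\mathbb B$ as long as this driver has small variation. Taking $z=X_a$ and $r$ a large multiple of $|\bw|_J$, we obtain
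\begin{equation}\label{dist}
d(X_a,X_b)\wedge1\le C|\bw|_J .
\end{equation}
Likewise, a point $z'$ with $d(z,z')\le cr$ has coordinates of norm at most $Cd(z,z')/r$.

\subsection{Path signatures and non-degenerate directions.}

Let $\mathfrak g$ be the free nilpotent Lie algebra of step $l_0$ generated by $\mathrm e_1,\dots,\mathrm e_m$. Let $S_s$ be the signature of $\bw$ on $[a,s]$, truncated at order $l_0$. For $J=[a,b]$, set
\[
\cy(\bw;J):=\min_{\lambda\in\mathfrak g^*,\,|\lambda|=1}\ \max_{i\le m,\ s\in J}|\lambda(\operatorname{Ad}_{S_s}\mathrm e_i)|.
\]
This quantity is continuous in $\bw$ and invariant under reparametrization. By homogeneity,
\begin{equation}\label{yscale}
\cy(\nu\bw;J)\ge\nu^{l_0-1}\cy(\bw;J),\qquad 0<\nu\le1 .
\end{equation}

\begin{lem}\label{l:Y}
The variable $\cy(\bB;[0,1])$ has negative moments of all orders. In particular, some smooth path $w^0$ satisfies $\cy(w^0)>0$.
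\end{lem}

\begin{proof}
The smallest eigenvalue of the Malliavin matrix of $\log S_1$ has all negative moments, by \cite{BFO}; see also \cite[Section 5.3]{GOT}. The derivative of $S_1$ in a direction $g$, translated on the right to the identity, is $\sum_i\int_0^1\operatorname{Ad}_{S_s}\mathrm e_i\,dg^i_s$. The differential of $\exp$ and its inverse are polynomial. Hence, with $f_i(s)=\lambda(\operatorname{Ad}_{S_s}\mathrm e_i)$, the variable $\min_{|\lambda|=1}\sum_i\|f_i\|_{\mathcal H}$ has all negative moments. Here $\mathcal H$ is the space of Wiener integrands. Since $1/2-H<1/4<\gamma$, interpolation gives
\[
\|f_i\|_{\mathcal H}\le C\|f_i\|_{C^{1/4}}\le C\|f_i\|_\infty^{1-1/(4\gamma)}(1+\Lambda)^{C}.
\]
This proves the first claim. The second follows because $\bB$ is a limit of smooth paths.
\end{proof}

Divide $J$ into equal cells. A \emph{bump} is a smooth path which increases by $1$ in one coordinate during one cell and is otherwise constant. All bumps are rescaled copies of one fixed monotone profile.

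\begin{lem}\label{l:dir}
Let $X$ solve the equation driven by $\bw$ on $J=[a,b]$, either for the fields $V$, or for the fields $\hat V$ inside $\frac12\mathbb B$. Assume that $|\bw|_J\le1$ and that the variation of $\bw$ on each cell is at most $\omega$. There are constants $c_1,C_1$ such that, if
\[
\mu:=c_1\cy(\bw;J)-C_1|\bw|_J^{l_0}-C_1\omega>0,
\]
then some $N$ bumps $\chi_1,\dots,\chi_N$ give $|\det\partial_\xi X_b|\ge c\mu^N$ in \eqref{deriv}.
\end{lem}

\begin{proof}
For any field $W$ we have $d(\mathcal J_s^{-1}W(X_s))=\sum_j\mathcal J_s^{-1}[V_j,W](X_s)\,dw^j_s$. The Euler estimate therefore gives
\[
\mathcal J_s^{-1}V_i(X_s)=\Xi(\operatorname{Ad}_{S_s}\mathrm e_i)+O(|\bw|_J^{l_0}),
\]
where $\Xi:\mathfrak g\to\R^N$ is the linear map sending $\mathrm e_{[\alpha]}$ to $V_{[\alpha]}(X_a)$. Hypoellipticity gives $|\Xi^*\zeta|\ge c$ for unit vectors $\zeta$. The left side oscillates by at most $C\omega$ on each cell. So for every unit $\zeta$, there is a bump for which the sum of integrals in \eqref{deriv} has a component of size at least $\mu$ along $\zeta$. Choose the bumps one at a time, each time with $\zeta$ orthogonal to the vectors already obtained.
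\end{proof}

\section{The case of fractional Brownian motion.}\label{s3}

\subsection{Survival above one barrier.}

In this subsection $b$ is a scalar fractional Brownian motion, and $H\in(0,1)$ is arbitrary. Set
\[
\mathcal P(f):=\P(b_s+f(s)\ge0\text{ for }s\in[0,1]),\qquad p_0:=\P(b\ge1\text{ on }[1/2,1])>0.
\]
For a constant $\ep>0$, $\mathcal P(\ep)$ is the usual survival probability. The function $\log\mathcal P$ is concave, because Gaussian measures are log-concave. The covariance of $b$ is nonnegative on $[0,\infty)$. By Slepian's inequality, any two events of the form $\{b\ge f\text{ on }J\}$ with $J\subset[0,\infty)$ are therefore positively correlated.

\begin{lem}\label{l:move}
For $K\ge1$ we have $\mathcal P(K\ep)\le CK^C\mathcal P(\ep)$. For $\lambda\ge1$ and $h,r\in(0,1]$,
\begin{equation}\label{move}
\P\big(b_s\ge-\lambda e_h(s)\text{ for }s\le r\big)\le Cr^{-C}e^{C\lambda}\,\mathcal P(h^H).
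\end{equation}
\end{lem}

\begin{proof}
By scaling, $\mathcal P(2^H\ep)=\P(b\ge-\ep\text{ on }[0,1/2])$. Slepian's inequality gives $\mathcal P(\ep)\ge p_0\mathcal P(2^H\ep)$, and the first claim follows.

Let $f_j=2^{-jH}\mathbf 1_{[2^{-j-1},2^{-j}]}$ for $j\ge0$. Slepian's inequality and scaling give $\mathcal P(\ep-f_j)\ge p_0\mathcal P(\ep)$. Consider a finite sum $f=\sum a_jf_j$ with $a_j\ge0$, and put $a=\sum a_j$. Then
\[
\ep=\frac{1}{1+a}(\ep+f)+\sum_j\frac{a_j}{1+a}(\ep-f_j).
\]
By concavity, $(1+a)\log\mathcal P(\ep)\ge\log\mathcal P(\ep+f)+a\log(p_0\mathcal P(\ep))$. In other words,
\[
\mathcal P(\ep+f)\le p_0^{-a}\,\mathcal P(\ep).
\]
On $[0,1]$ we have
\[
e_h\le3h^H+\sum_{j:\,2^{-j}\ge h}\big(2^{-j\eta}+2(2^jh)^\eta\big)f_j ,
\]
and the coefficients have a bounded sum. Together with the first claim, this proves \eqref{move} for $r=1$. For $r<1$, use Slepian's inequality again, along with its consequence $\P(b\ge0\text{ on }[r,1])\ge p_0^{1+\log_2(1/r)}$.
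\end{proof}

\begin{prop}\label{p:pers}
For $h\in(0,1]$ we have $\mathcal P(h^H)\asymp h^{1-H}$.
\end{prop}

\begin{proof}
We may assume that $h\le1/2$. Put $\Delta=\inf_{[h,1]}b-\inf_{[0,1]}b\ge0$. By stationarity of increments and scaling,
\begin{equation}\label{delta}
\E\Delta=\big(1-(1-h)^H\big)\,\E\sup_{[0,1]}b\asymp h .
\end{equation}

\noindent\emph{Upper bound.} Let $g$ be a smooth nondecreasing path, equal to $0$ before time $0$ and to $2h^H$ after time $h$, with $\|g\|\le C$. If $b\ge-h^H$ on $[0,1]$, then $\Delta(b+g)\ge h^H$ and $b-g\ge-3h^H$. By \eqref{cs}, \eqref{delta} and Lemma \ref{l:move},
\[
\mathcal P(h^H)^2\le C\,\P(\Delta\ge h^H)\,\mathcal P(3h^H)\le Ch^{1-H}\mathcal P(h^H).
\]

\noindent\emph{Lower bound.} Put $Z=h^{-H}\sup_{[0,h]}|b|$. If $\Delta>0$, the minimum is attained in $[0,h]$. In that case $\Delta\le2Zh^H$, and $b_{h,h+s}\ge-2Ze_h(s)$ for $s\le1/2$. Condition on $\cf_{[0,h]}$ and apply Lemma \ref{l:cond}, using \eqref{move} and Lemma \ref{l:pred}(ii). This gives
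\[
\E\Delta\le Ch^H\,\E\big[Ze^{C(Z+Z')}\big]\,\mathcal P(h^H),
\]
where $Z'$ is a Gaussian seminorm with bounded mean. The expectation is bounded by Fernique's theorem, and \eqref{delta} concludes the proof.
\end{proof}

\subsection{Survival at both ends.}

We return to the $m$-dimensional process. Fix $h,h'\in(0,1]$ and unit vectors $n,n'\in\R^m$. For $\lambda\ge1$ and $r\le1/2$, set
\[
A(\lambda,r):=\big\{n\cdot B_s\ge-\lambda e_h(s)\text{ and }n'\cdot B_{1,1-s}\ge-\lambda e_{h'}(s)\text{ for }s\le r\big\},
\]
\[
\Pi:=(hh')^{1-H}.
\]
In the upper bounds we also allow $(n,h)=(0,1)$ or $(n',h')=(0,1)$, which removes one constraint. The sets $A(\cdot,r)$ have the structure required in Lemma \ref{l:cond}, for a seminorm which satisfies
\begin{equation}\label{semi}
\sup_{s\le r}\max\Big\{\frac{|w_{0,s}|}{e_h(s)},\frac{|w_{1,1-s}|}{e_{h'}(s)}\Big\}\le \mathcal N_r(w):=\int_0^ru^{-\beta}\big(|\dot w_u|+|\dot w_{1-u}|\big)\,du .
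\end{equation}
For $\mu\in\R$ we also consider
\[
A^\mu:=\big\{n\cdot B_s\ge-h^H-\mu s^\beta\text{ and }n'\cdot B_{1,1-s}\ge-h'^H-\mu s^\beta\text{ for }s\le1/2\big\}.
\]
Note that $A^\mu\subset A(1\vee\mu,1/2)$.

\begin{prop}\label{p:two}
We have $\P(A(\lambda,r))\le Cr^{-C}e^{C\lambda}\Pi$. If $n,n'$ are unit vectors, then $\P(A^{-1})\ge c\Pi$.
\end{prop}

\begin{proof}
\emph{Step 1: decoupling.} The covariance between increments on the two sides of $1/2$ has the kernel
\[
H(2H-1)(u-s)^{2H-2}=a_H\int_0^\infty e^{-\mu(1/2-s)}e^{-\mu(u-1/2)}\mu^{1-2H}d\mu,\qquad s<\tfrac12<u,
\]
where $a_H=H(2H-1)/\Gamma(2-2H)$. Let $W$ be an $m$-dimensional Brownian motion independent of $B$. Define a process $G$ by $G_0=0$ and
\[
\dot G_s=\varsigma(s)\,|a_H|^{1/2}\int_0^\infty e^{-\mu|s-1/2|}\mu^{1/2-H}dW_\mu ,
\]
where $\varsigma=1$ before time $1/2$ and $\varsigma=-\operatorname{sgn}a_H$ after it. The cross covariances of $B$ and $G$ cancel, so the increments of $B+G$ on $[0,1/2]$ and on $[1/2,1]$ are independent. Since $\|\dot G_s\|_{L^2}\le C|s-1/2|^{H-1}$, the seminorm $\mathcal N:=\mathcal N_{1/2}(G)$ has finite mean. Fix $K$ with $\P(\mathcal N\le K)\ge1/2$.

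\emph{Step 2: upper bound.} We have $\P(B\in A(\lambda,r))\le2\P(B+G\in A(\lambda+K,r))$. The last probability is a product of two factors, one for each end. Condition on $G$ in the first factor and use \eqref{move} and Proposition \ref{p:pers}. This bounds it by $Cr^{-C}h^{1-H}\E e^{C(\lambda+K+\mathcal N)}$. The second factor is treated in the same way.

\emph{Step 3: lower bound.} By the same factorization,
\[
\P(B+G\in A^K)\ge\tfrac14\mathcal P(h^H)\mathcal P(h'^H)\ge c\Pi .
\]
By Step 2, the part of this event where $\mathcal N>K'$ has probability at most $C\Pi\,\E[e^{C\mathcal N};\mathcal N>K']$. Taking $K'$ large, we obtain $\P(B\in A^{K+K'})\ge c\Pi$.

Let $\psi\ge0$ be supported in $[0,1/2)$, smooth on $(0,\infty)$ and equal to $s^{\beta-1}$ on $(0,1/4]$. Define $g$ by $\dot g_s=M(\psi(s)n-\psi(1-s)n')$. Since $|\hat\psi(\omega)|\le C(1+|\omega|)^{-\beta}$ and $\beta>H$, we have $\|g\|\le CM$. For a large constant $M$,
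\[
A^{K+K'}+g\subset A^{-1},\qquad A^{K+K'}-g\subset A^{K+K'+CM}.
\]
Now \eqref{cs} and Step 2 give $c\Pi^2\le C\Pi\,\P(A^{-1})$.
\end{proof}

The next result replaces the Markov property in the rest of the paper.

\begin{prop}\label{p:weight}
Let $\lambda\ge1$ and $r\le1/4$.

\noindent(i) If $Z\ge0$ is measurable with respect to $\cf_{[r,1-r]}$, or with respect to $\cf_{[1,1+h']}$, then
\[
\E[Z\mathbf 1_{A(\lambda,r)}]\le Cr^{-C}e^{C\lambda}\,\Pi\,\|Z\|_{L^2}.
\]
(ii) For $u\ge0$ we have $\P(A(\lambda,r),\ \Lambda\ge u)\le Cr^{-C}e^{C\lambda-cu^2}\Pi$.
\end{prop}

\begin{proof}
Let $g=\E[B\,|\,\cf_{[r,1-r]}]$. By Lemma \ref{l:pred}(i), $\|\dot g_s\|_{L^2}\le Cr^{-3}$ within distance $r/2$ of $\{0,1\}$. For $r_1=r^{3/(1-\beta)}\le r/2$ we thus have $\E\mathcal N_{r_1}(g)\le C$. Apply Lemma \ref{l:cond} and Proposition \ref{p:two} to the larger event $A(\lambda,r_1)$.

Now let $g=\E[B\,|\,\cf_{[1,1+h']}]$. The seminorm on the left of \eqref{semi} has bounded mean, by Lemma \ref{l:pred}(i) near time $0$ and by Lemma \ref{l:pred}(ii), reflected in time, near time $1$. So Lemma \ref{l:cond} applies again, and (i) is proved.

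For (ii) we may assume that $u\ge1$. Cut $(0,1)$ into the blocks $[2^{-j-1},2^{-j}]$ and $[1-2^{-j},1-2^{-j-1}]$, $j\ge1$. Their lengths decrease geometrically, so $\Lambda\le C\sup_J\|\bB\|_J$, the supremum being over all blocks. For a block of index $j$ we have $\P(\|\bB\|_J\ge cu)\le C\exp(-cu^24^{j\eta})$. Apply (i) to the indicator of this event, with $r\wedge2^{-j-1}$ in place of $r$, and sum over $j$.
\end{proof}

\section{Hypoelliptic case: upper estimate.}\label{s4}

Fix $t$ and put $\sigma=t^H$. In this section and the next we rescale time, so that $X$ solves $dX=\sigma V(X)\,dB$ and time $t$ becomes time $1$. The exit time $\tau$ is measured in the new clock. For $h\in(0,1]$ we set
\[
\Lambda':=h^{-H}|\bB|_{[1,1+h]},
\]
which has Gaussian tails uniformly in $h$.

\begin{prop}\label{p:up}
Let $\sigma\le1$ and $x,y\in D$. For every sufficiently small Euclidean ball $U$ centered at $y$, the following bounds hold.

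\noindent(i) $\P(\tau>1,\ X_1\in U)\le C|U|\,\Psi_t(x)\Psi_t(y)\,\Gamma_c(t,x,y)$.

\noindent(ii) If $h\le1$ and $k=\rho(y)/(\sigma h^H)$, then
\[
\P(1<\tau\le1+h,\ X_1\in U)\le C|U|\,\Psi_t(x)\,h^{1-H}e^{-ck^2}\,\Gamma_c(t,x,y).
\]
\end{prop}

\begin{proof}
Let $E$ be the event to be estimated.

\emph{Step 1: choice of a scale.} Put $\delta_j=2^{-j}$, $J_j=[1-2\delta_j,1-\delta_j]$ and $Y_j=\cy(\delta_j^{-H}\bB;J_j)$. Each $Y_j$ has the law of $\cy(\bB;[0,1])$. Call $j$ \emph{good} if
\[
\Lambda\le\delta_j^{-\eta}\quad\text{and}\quad Y_j\ge\delta_j^\eta .
\]
Fix a large constant $j_0$. Almost surely some $j\ge j_0$ is good. Let $E_j$ be the part of $E$ on which $j$ is the first such index. Call a smooth path $g$ an \emph{admissible shift} if $\dot g$ is supported in $J_j$ and $|\dot g|\le1$. Below, $E_j^+$ denotes an event which contains every translate of $E_j$ by an admissible shift.

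\emph{Step 2: a slicing inequality.} We claim that
\begin{equation}\label{slice}
\P(E_j)\le C2^{Cj}\,\frac{|U|}{v(y,\sigma)}\,\P(E_j^+).
\end{equation}
Write $\delta=\delta_j$ and use the coordinates $\Phi=\Phi_{y,\sigma}$, in which the driver is $\bB$. On $E_j$ we have $X_1\in U$ and $|\bB|_{[1-2\delta,1]}\le2\delta^{H-2\eta}$. Since $j_0$ is large, the solution stays in $\frac12\mathbb B$ during $[1-2\delta,1]$. So do its perturbations by admissible shifts, which agree with it at time $1-2\delta$.

By \eqref{yscale}, $\cy(\bB;J_j)\ge\delta^{H(l_0-1)+\eta}$. Divide $J_j$ into cells of length $\delta^K$, where $K$ is a large fixed integer. By \eqref{exps}, Lemma \ref{l:dir} applies with $\mu\ge\delta^C$. So for each path in $E_j$ there is an $N$-tuple $\chi$ of bumps such that
\[
F(\xi):=\Phi^{-1}\big(X_1(B+\xi\cdot\chi)\big)
\]
satisfies $|\det DF(0)|\ge\delta^C$. The first two derivatives of $F$ are bounded near $0$. Hence, for $a=\delta^{C'}$ with $C'$ large, $F$ is injective on $\{|\xi|\le2a\}$ and its Jacobian there is at least $\delta^C$. Enlarging $C'$, we may also assume that $\xi\cdot\chi$ is admissible and that $\|\xi\cdot\chi\|\le1$ on this ball.

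There are at most $\delta^{-C}$ tuples. It therefore suffices to bound the part of $E_j$ on which one given tuple $\chi$ works. Write $B=B'+\zeta\cdot\chi$, where $\zeta\in\R^N$ is independent of $B'$ and has a density $\varphi(\zeta)$ proportional to $\exp(-\|\zeta\cdot\chi\|^2/2)$. By Jensen's inequality,
\[
\varphi(\zeta)\le Ca^{-N}\int_{|z-\zeta|\le a}\varphi(z)\,dz .
\]
Fix $B'$, and let $\Sigma$ be the set of $\zeta$ for which the path lies in the part of $E_j$ under consideration. For any $z$, the set $\Sigma\cap\{|\zeta-z|\le a\}$ is empty unless $B'+z\cdot\chi\in E_j^+$. If it is not empty, it lies within $2a$ of one of its points. Its measure is then at most $\delta^{-C}|\Phi^{-1}U|$, by the change of variables $F$. Fubini's theorem gives
\[
\int_\Sigma\varphi\le Ca^{-N}\delta^{-C}|\Phi^{-1}U|\ \P(E_j^+\,|\,B').
\]
Since $|\Phi^{-1}U|\le C|U|/v(y,\sigma)$, the claim \eqref{slice} follows.

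\emph{Step 3: survival implies the linear constraints.} For $z\in D$, set
\[
(n(z),h(z)):=\Big(\frac{V\rho(z)}{|V\rho(z)|},\Big(\frac{\rho(z)}\sigma\Big)^{1/H}\Big)\quad\text{if }\rho(z)\le\kappa\sigma,
\]
and $(n(z),h(z)):=(0,1)$ otherwise. Then $h(z)^{1-H}\asymp\Psi_t(z)$.

On $E_j$, for $s\le\delta_j$, we have $\Lambda^2s^{2\gamma}\le s^{2H-4\eta}\le s^\beta$. So \eqref{taylor} gives
\begin{align*}
0&<\rho(X_s)\le\rho(x)+\sigma V\rho(x)\cdot B_s+C\sigma^2s^\beta,\\
0&<\rho(X_{1-s})\le\rho(X_1)+\sigma V\rho(X_1)\cdot B_{1,1-s}+C\sigma^2s^\beta .
\end{align*}
We also have $|B_{1,1-s}|\le1$. Take $U$ so small that $\rho(y)/2\le\rho\le2\rho(y)$ and $\sigma|V\rho-V\rho(y)|\le\rho(y)$ on $U$. It follows that $E_j\subset A(C,\delta_j)$, with the parameters $(n(x),h(x))$ and $(n(y),h(y))$. This event is invariant under admissible shifts.

\emph{Step 4: proof of (i).} If $U$ is small, \eqref{dist} gives $\Lambda\ge u_0:=c(d(x,y)\wedge1)/\sigma$ on $E_j$. If $j>j_0$, then in addition $j-1$ is not good. An admissible shift $g$ leaves $Y_{j-1}$ unchanged, and $\Lambda(B)\le C(1+\Lambda(B+g))$. So for $j>j_0$ we may take
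\[
E_j^+=A(C,\delta_j)\cap\{C(1+\Lambda)\ge u_0\}\cap\Big(\{C(1+\Lambda)\ge\delta_{j-1}^{-\eta}\}\cup\{Y_{j-1}<\delta_{j-1}^\eta\}\Big).
\]
For $j=j_0$ we omit the last condition. Proposition \ref{p:weight} and Lemma \ref{l:Y} give, for every $M$,
\begin{equation}\label{twob}
\P(E_j^+)\le C2^{Cj}\,\Pi\,e^{-cu_0^2},\qquad \P(E_j^+)\le C_M2^{Cj-Mj}\,\Pi ,
\end{equation}
where $C$ does not depend on $M$. Take the geometric mean with $M$ large, insert it in \eqref{slice} and sum over $j$. This proves (i) with $v(y,\sigma)$ in place of $v(x,\sigma)$. By \eqref{vol}, the ratio of these volumes is at most $C(1+u_0)^C$, which is absorbed by the exponential.

\emph{Step 5: proof of (ii).} Now \eqref{taylor} also forces $\Lambda'\ge ck$ on $E$. This condition is invariant under admissible shifts, so we add it to $E_j^+$.

If $\rho(y)\le\kappa\sigma$, we use the parameters $(n(y),h)$ at the terminal end, with $\lambda=C(1+k)$. The bounds \eqref{twob} acquire a factor $e^{Ck}$, and Proposition \ref{p:weight}(i) supplies the third bound $C2^{Cj}\Pi e^{Ck-ck^2}$. The geometric mean of the three bounds proves (ii).

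If $\rho(y)>\kappa\sigma$, we use the parameters $(0,1)$ and argue in the same way. In this case $k\ge\kappa h^{-H}$, so the factor $h^{1-H}$ comes from $e^{-ck^2}\le Ch^{1-H}e^{-ck^2/2}$.
\end{proof}

\section{Hypoelliptic case: lower estimate.}\label{s5}

\begin{prop}\label{p:low}
There are $\sigma_0,r_0>0$ with the following property. Let $\sigma\le\sigma_0$ and $x,y\in D$. Assume that $d(x,y)<r_0$, or that $D$ is bounded and connected. For every sufficiently small Euclidean ball $U$ centered at $y$, the following bounds hold.

\noindent(i) $\P(\tau>1,\ X_1\in U)\ge c|U|\,\Psi_t(x)\Psi_t(y)\,\Gamma_C(t,x,y)$.

\noindent(ii) If $h\le1$ and $\sigma h^H\le\rho(y)\le2\sigma h^H$, then
\[
\P(1<\tau\le1+h,\ X_1\in U)\ge c|U|\,\Psi_t(x)\,h^{1-H}\,\Gamma_C(t,x,y).
\]
\end{prop}

\begin{proof}
In Steps 1--4 we assume that $d(x,y)<r_0$. The constants $\sigma_0$ and $r_0$ are chosen after all the others.

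\emph{Step 1: a good event.} Let $n=V\rho(x)/|V\rho(x)|$ if $\rho(x)\le\kappa$, and let $n$ be any unit vector otherwise. Define $h_x$ by
\[
h_x^H=1\wedge\frac{\rho(x)}{2\sigma(1+\|V\rho\|_\infty)}.
\]
Define $n'$ and $h_y$ in the same way from $y$. With these parameters, $\Pi\asymp\Psi_t(x)\Psi_t(y)$. Put
\[
\mathcal G:=A^{-1}\cap\{\Lambda\le K\}.
\]
In case (ii), add the condition $\Lambda'\le K$. In that case $h_y\asymp h$, so $A^{-1}$ is contained in an event $A(C,1/4)$ with terminal parameter $h$. By Propositions \ref{p:two} and \ref{p:weight}, we can fix $K$ so that $\P(\mathcal G)\ge c\Pi$.

\emph{Step 2: a family of controls.} Put $R=L(\sigma+d(x,y))$, where $L$ is a large constant, and use the coordinates $\Phi=\Phi_{x,R}$. Fix $\nu>0$ so small that drivers of length at most $4\nu$ keep the solution from $0$ inside $\frac14\mathbb B$. Dilate the path $w^0$ of Lemma \ref{l:Y} so that its length is at most $\nu/16$ and so that Lemma \ref{l:dir} applies to it with $\mu\ge c$, for cells of a fixed length. This is possible by \eqref{yscale}.

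Let $w$ be a smooth path which is constant outside $[1/4,3/4]$. During $[1/4,1/2]$ it runs along the segment $\nu n$ and then along $w^0$. During $[1/2,3/4]$ it retraces its steps. Let $\chi$ be the bumps given by Lemma \ref{l:dir} on the time interval occupied by $w^0$. Put $w^\xi=w+\xi\cdot\chi$, and let $F_0(\xi)$ be the endpoint of the solution from $0$ driven by $w^\xi$. Then $F_0(0)=0$ and $|\det DF_0(0)|\ge c$. Hence there are constants $a\le\nu/(8N)$ and $a'>0$ such that $F_0$ is a diffeomorphism on $\{|\xi|\le a\}$, with $|F_0|\ge3a'$ on the boundary of this ball.

Let $X^\xi$ be the solution obtained when $B$ is replaced by $B+(R/\sigma)w^\xi$, and set $F(\xi)=\Phi^{-1}(X_1^\xi)$. In the coordinates $\Phi$ its driver is $(\sigma/R)\bB+w^\xi$. On $\mathcal G$ the first term has norm at most $K/L$. For large $L$, continuity of the solution map gives $|F-F_0|\le a'$. By degree theory, $F$ takes every value of norm at most $a'$. These values include $\Phi^{-1}U$, whose points have norm at most $C/L$. Since $F$ is $C$-Lipschitz, on $\mathcal G$ we get
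\begin{equation}\label{cover}
\big|\{|\xi|\le a:\ X_1^\xi\in U\}\big|\ge c\,|\Phi^{-1}U|\ge c\,|U|/v(x,R).
\end{equation}

\emph{Step 3: these solutions survive.} Work on $\mathcal G$, with $\xi$ in the set in \eqref{cover}. If $\rho(x)>\kappa/2$, the solution stays in $B_d(x,CR)$, and this ball lies in $D$ when $R$ is small. So assume that $\rho(x)\le\kappa/2$. Then $\rho(y)\le\kappa$.

Let $\ell(s)$ be the length of $w^\xi$ on $[0,s]$. By construction $n\cdot w^\xi_s\ge\ell(s)/2$ for $s\le1/2$. By \eqref{taylor} and the definition of $A^{-1}$,
\begin{equation}\label{surv}
\rho(X^\xi_s)\ge\frac{\rho(x)}2+\kappa\sigma s^\beta+\frac\kappa2R\ell(s)-C\sigma^2K^2s^{2\gamma}-CR^2\ell(s)^2 .
\end{equation}
Since $2\gamma>\beta$, the right side is positive once $\sigma$ and $R$ are small.

For the second half, let $\ell'(s)$ be the length of $w^\xi$ on $[1-s,1]$. Then $n\cdot w^\xi_{1,1-s}\ge\ell'(s)/2$. As $|V\rho(X_1^\xi)-V\rho(x)|\le Cr_0$, we obtain $V\rho(X_1^\xi)\cdot w^\xi_{1,1-s}\ge\kappa\ell'(s)/4$. If $U$ is small enough, we also have
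\[
\rho(X_1^\xi)+\sigma V\rho(X_1^\xi)\cdot B_{1,1-s}\ge\frac{\rho(y)}4+\kappa\sigma s^\beta .
\]
The backward version of \eqref{taylor} now gives $\rho(X^\xi_{1-s})>0$ for $s\le1/2$, exactly as in \eqref{surv}. Hence $X^\xi$ stays in $D$ up to time $1$.

In case (ii), we shift the noise by one more path $g$. It moves along the segment $-K_1h^Hn'$ during $[1,1+h]$, is constant elsewhere, and satisfies $\|g\|\le CK_1$. By \eqref{taylor},
\[
\rho(X^\xi_{1+h})\le\sigma h^H\big(3+CK-\kappa K_1/2\big)+C\sigma^2h^{2H}(K+K_1)^2 .
\]
This is negative if $K_1$ is large and $\sigma_0$ is then taken small. So the solution exits during $(1,1+h]$. In case (i) we put $g=0$.

\emph{Step 4: the cost of the shift.} The total shift is $g^\xi=(R/\sigma)w^\xi+g$. It is a linear combination, with bounded coefficients, of $N+2$ fixed paths of norm at most $CR/\sigma$. The Wiener integrals of these paths are independent of the event $A(1,1/4)$. This event contains $\mathcal G$ and has probability at most $C\Pi$. Consequently there is $\mathcal G'\subset\mathcal G$ with $\P(\mathcal G')\ge c\Pi$ on which $|I(g^\xi)|\le CR/\sigma$ for all $|\xi|\le a$.

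Let $E$ be the event to be estimated. By \eqref{cm},
\[
\P(E)\ge e^{-CR^2/\sigma^2}\,\P(\mathcal G',\ B+g^\xi\in E).
\]
Average over $|\xi|\le a$, and use \eqref{cover} and Step 3. We get
\[
\P(E)\ge c\,\Pi\,e^{-CR^2/\sigma^2}\,|U|/v(x,R).
\]
In view of \eqref{vol}, this is the claimed bound.

\emph{Step 5: distant points.} Let $D$ be bounded and connected, and let $d(x,y)\ge r_0$. It suffices to prove the bounds with $e^{-C/\sigma^2}$ in place of $\Gamma_C$. By compactness, it suffices to do so for $(x,y)$ near a given $(x_0,y_0)\in\bar D\times\bar D$, with constants and $\sigma_0$ depending on that pair.

Take $R=1$, use the ambient coordinates, and choose a control $w$ which steers $x_0$ to $y_0$ as follows. If $x_0\in\partial D$, it runs along a short segment in the direction $V\rho(x_0)$ during $[1/4,1/3]$. If $y_0\in\partial D$, it runs along a short segment in the direction $-V\rho(y_0)$ during $[2/3,3/4]$. During $[1/3,2/3]$ it joins the two resulting points of $D$ inside $D$, which is possible by the Chow--Rashevskii theorem. This middle part includes a small copy of $w^0$ followed by its reversal. At all other times $w$ is constant.

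Step 2 applies when $a$, $\sigma$ and the neighborhood of $(x_0,y_0)$ are small. The estimates of Step 3 give survival on $[0,1/3]$ if $x_0\in\partial D$, and on $[2/3,1]$ if $y_0\in\partial D$. At the remaining times the trajectory driven by $w$ stays at a positive distance from $\partial D$, so survival follows by continuity. The exit argument in Step 3, and Step 4, are unchanged.
\end{proof}

\section{Completing the proofs of the main results.}\label{s6}

\subsection{The killed density and the exit law.}

\begin{proof}[Proof of Theorem \ref{t1}]
The law of $X_t$ is absolutely continuous \cite{CHLT}. Apply Lebesgue's differentiation theorem to parts (i) of Propositions \ref{p:up} and \ref{p:low}, with $t_0=\sigma_0^{1/H}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We return to the original clock. Let $f\ge0$ be continuous with compact support in $(0,1)\times\R^N$, and put $t_i=(1+h)^i$ for $i\in\mathbb Z$. By continuity of the paths,
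\[
\E[f(\tau,X_\tau);\tau<\infty]=\lim_{h\to0}\sum_i\E\big[f(t_i,X_{t_i});\ t_i<\tau\le t_i(1+h)\big].
\]
By Proposition \ref{p:up}(ii), the $i$-th term is at most
\[
Ch^{1-H}\,\Psi_{t_i}(x)\int_Df(t_i,y)\,\Gamma_c(t_i,x,y)\exp\Big(-c\frac{\rho(y)^2}{(t_ih)^{2H}}\Big)dy .
\]
Since $|\nabla\rho|\asymp1$ near $\partial D$, the coarea formula bounds the integral by
\[
C(t_ih)^H\Big(\int_{\partial D}f(t_i,z)\,\Gamma_c(t_i,x,z)\,dS(z)+o(1)\Big),
\]
uniformly in $i$. Now $h^{1-H}(t_ih)^H=t_i^{H-1}(t_{i+1}-t_i)$. Passing to the limit in the Riemann sums, we obtain
\[
\E[f(\tau,X_\tau);\tau<\infty]\le C\int_0^1\!\!\int_{\partial D}f(t,z)\,t^{H-1}\Psi_t(x)\,\Gamma_c(t,x,z)\,dS(z)\,dt .
\]
This proves absolute continuity on $\{\tau<1\}$, together with the upper bound. Replacing $V$ by $T^HV$ gives absolute continuity on $\{\tau<T\}$ for every $T$.

For the lower bound, take $f$ supported in the stated range. Repeat the argument with Proposition \ref{p:low}(ii), integrating over the layer $(t_ih)^H\le\rho\le2(t_ih)^H$.
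\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
The last claim is Proposition \ref{p:pers}, rescaled. For the density take $\rho=\arctan$. The condition $H>1/4$ was used only to lift $B$ and in Lemma \ref{l:Y}. A scalar path has a canonical lift of any order, and here $l_0=1$ and $\cy\equiv1$. So the proof of Theorem \ref{t1} applies for all $H\in(0,1)$, without the condition $\eta<H-1/4$. The density and the claimed bounds scale in the same way under $(t,x,y)\mapsto(\mu^{1/H}t,\mu x,\mu y)$. Taking $\mu$ small removes the restrictions on $t,x,y$.
\end{proof}

\subsection{Large times and the Poisson kernel.}

From now on $D$ is bounded and connected. Let $\mathcal Z_T$ be the event that the equation has a solution, from some initial point, which stays in $\bar D$ during $[0,T]$.

\begin{lem}\label{l:stay}
We have $\P(\mathcal Z_T)\le C\exp(-cT^c)$.
\end{lem}

\begin{proof}
By the Chow--Rashevskii theorem, each point of $\bar D$ has a neighborhood which some smooth control carries outside $\bar D$. Cover $\bar D$ by finitely many such neighborhoods. Concatenate the corresponding controls, each followed by its reversal, into a path $w$ on $[0,1]$. Every solution driven by $w$ leaves $\bar D$ at some time. The same is true for all drivers in a neighborhood $O$ of $w$ in rough path space.

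By the variational embedding of the Cameron--Martin space \cite[Section 15.2]{FV} and scaling, there is $q\ge1$ with $1/q>\max(H,1-\gamma)$ such that
\[
|g|_{q\text{-var};[0,n]}\le Cn^H\|g\| .
\]
For $H\ge1/2$ one can take $q=1$. Choose a neighborhood $O'$ of $w$ such that $O'+g\subset O$ whenever $|g|_{q\text{-var}}\le c$. By the support theorem \cite[Section 15.8]{FV}, $p:=\P(\bB|_{[0,1]}\in O')$ is positive.

Let $\mathcal A$ be the event that the noise lies in $O'$ on at least $pn/2$ of the intervals $[i-1,i]$, $1\le i\le n$. By stationarity, $\P(\mathcal A)\ge p/2$. If a shift $g$ sends a path of $\mathcal A$ into $\mathcal Z_n$, then its $q$-variation exceeds $c$ on each of these intervals. Hence $\|g\|\ge cn^{1/q-H}$. Borell's inequality gives $\P(\mathcal Z_n)\le C\exp(-cn^{2/q-2H})$.
\end{proof}

\begin{lem}\label{l:large}
For almost every $t\ge1$ and $z\in\partial D$, we have $q(t,x,z)\le C\rho(x)^\theta\exp(-ct^c)$.
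\end{lem}

\begin{proof}
We repeat the proof of Proposition \ref{p:up}(ii) for $\sigma=t^H\ge1$, with three changes. We use the coordinates $\Phi_{y,1}$, in which the driver is $\sigma\bB$. We replace the condition $\rho(z)\le\kappa\sigma$ by $\rho(z)\le\kappa$. Finally, we start the index $j$ at $j_1=j_0+\lceil K'\log\sigma\rceil$, with $K'$ large.

The inequalities \eqref{exps} are strict, so for $j\ge j_1$ the additional powers of $\sigma$ in Steps 2 and 3 are absorbed by powers of $\delta_j$. These two steps remain valid, with $v(y,1)\asymp 1$ in place of $v(y,\sigma)$. When $\rho(y)>\kappa$, recovering the factor $h^{1-H}$ in Step 5 costs a power of $\sigma$.

We add to $E_j^+$ the event that some solution stays in $\bar D$ during the rescaled interval $[1/4,1/2]$. This event is $\cf_{[1/4,1/2]}$-measurable, is invariant under admissible shifts, and has probability $\P(\mathcal Z_{t/4})$. Proposition \ref{p:weight}(i) therefore supplies one more bound on $\P(E_j^+)$, with the factor $\P(\mathcal Z_{t/4})^{1/2}$. Taking geometric means and summing over $j\ge j_1$, we obtain
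\[
\P(1<\tau\le1+h,\ X_1\in U)\le C\sigma^C\,|U|\,\rho(x)^\theta h^{1-H}e^{-ck^2}\,\P(\mathcal Z_{t/4})^c .
\]
The limiting argument in the proof of Theorem \ref{t2} and Lemma \ref{l:stay} give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Lemma \ref{l:stay} shows that $\tau<\infty$ almost surely, so $P_D(x,z)=\int_0^\infty q(t,x,z)\,dt$. Put $r=d(x,z)\wedge1$. Since $D$ is bounded, $r\asymp d(x,z)$ and $v(x,r)\asymp v(x,d(x,z))$. Also $\rho(x)\le Cr$.

Substitute $\sigma=t^H$ in the upper bound of Theorem \ref{t2}. By \eqref{vol}, and because $N+\theta>1$,
\[
\int_0^1q(t,x,z)\,dt\le C\rho(x)^\theta\int_0^1\frac{e^{-cr^2/\sigma^2}}{\sigma^\theta\,v(x,\sigma)}\,d\sigma\le C\,\frac{\rho(x)^\theta\,r^{1-\theta}}{v(x,r)} .
\]
By Lemma \ref{l:large}, the times $t\ge1$ contribute at most $C\rho(x)^\theta$. This is dominated by the previous bound, since $v(x,r)\le Cr^N$.

For the lower bound, integrate the lower estimate of Theorem \ref{t2} over $\sigma\in[\sigma_0r/2,\sigma_0r]$. On this range $\Psi_t(x)\ge c(\rho(x)/r)^\theta$ and $\Gamma_C(t,x,z)\ge c/v(x,r)$, which completes the proof.
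\end{proof}

\end{document}
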